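\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Prop}{Proposition}[subsection]
\newtheorem{Thm}[Prop]{Theorem}
\newtheorem{Lemma}[Prop]{Lemma}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Db}{\mathrm{D}^{b}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Self-products of hyperk\"ahler and cubic fourfolds]{The Hodge conjecture for self-products of certain hyperk\"ahler and cubic fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We deform a semiregular Fourier--Mukai kernel to show that real multiplication by $\QQ(\sqrt5)$ is algebraic on hyperk\"ahler fourfolds of $K3^{[2]}$ type with Picard number at least three, under a splitting condition on a Clifford algebra. This proves the Hodge conjecture for the squares of the very general members of infinitely many eight-dimensional families of cubic fourfolds with real multiplication and no associated K3 surface.
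\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex projective hyperk\"ahler fourfold of $K3^{[2]}$ type, that is, a deformation of the Hilbert square of a K3 surface. Write $T(X)\subset H^2(X,\QQ)$ for its transcendental lattice, $q$ for the Beauville--Bogomolov form and $E_X$ for the algebra of Hodge endomorphisms of $T(X)$. We call a map between transcendental lattices \emph{algebraic} if it is induced by an algebraic cycle with rational coefficients. The Hodge conjecture for $X\times X$ requires all of $E_X$ to be algebraic. This problem contains the corresponding ones for K3 surfaces and for cubic fourfolds, through the Hilbert square and the variety of lines.

By Zarhin \cite{Z}, $E_X$ is a CM field or a totally real field. A CM field is spanned by isometries, and these are algebraic. For K3 surfaces this is due to Buskin \cite{Bu} and Huybrechts \cite{H3}, after work of Mukai and Nikulin, and for $X$ it is due to Markman \cite{M2}.

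Much less is known about real multiplication. Schlickewei \cite{S} treated double planes branched along six lines. Further K3 surfaces were treated by Varesco \cite{V} and Floccari \cite{F}. Van Geemen and Sch\"utt \cite{vGS} found explicit families with explicit cycles, among them a seven-dimensional one for $\QQ(\sqrt5)$, by deforming surfaces with a non-symplectic automorphism. Results for all K3 surfaces were announced in \cite{OA1,OA2}, but \cite{OA1} has been withdrawn, and we use neither. A theorem on K3 surfaces would in any case not settle the problem for $X$: in rank at least $20$, the lattice $T(X)$ need not be isometric to the transcendental lattice of a K3 surface. We know of no earlier example of this kind in which real multiplication was shown to be algebraic.

\vspace{2ex}
Put $E=\QQ(\sqrt5)$ and suppose that $E\subset E_X$. There is a unique symmetric $E$-bilinear form $Q$ on $T(X)$ with $q=\tr_{E/\QQ}Q$. Its even Clifford algebra $C^0(Q)$ describes the endomorphisms of the Kuga--Satake variety when $E=E_X$, see \cite{vG,S}. Here it appears in a different role.

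\begin{Theorem}\label{main}
Let $X$ be a projective fourfold of $K3^{[2]}$ type with $E=\QQ(\sqrt5)\subset E_X$ and Picard number at least three. If the Picard number is three, assume that $C^0(Q)$ splits at every finite place of its centre. Then all elements of $E$ are algebraic.
\end{Theorem}

The main case is Picard number three, where $T(X)$ has rank $20$. There we obtain

\begin{Theorem}\label{second}
\emph{(i)} Let $Y$ be a projective K3 surface, a projective fourfold of $K3^{[2]}$ type or a smooth cubic fourfold. Assume that $T(Y)$ has rank $20$ and endomorphism field $\QQ(\sqrt5)$, and that $C^0(Q)$ splits at every finite place of its centre. Then the Hodge conjecture holds for $Y\times Y$.

\emph{(ii)} There are infinitely many eight-dimensional families of cubic fourfolds whose very general member $Y$ satisfies these assumptions, while $T(Y)$ is not isometric, even up to a rational factor, to the transcendental lattice of a K3 surface.
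\end{Theorem}

In particular, the cubics in (ii) have no associated K3 surface, twisted or not. These theorems fall short of a full solution of the problem. They say nothing about other totally real fields, about Picard number one, or about the case in which $C^0(Q)$ does not split.

\vspace{2ex}
The proof starts from a single K3 surface, whose derived category consists of the graded matrix factorizations of $x^5+y^5+z^{10}+w^2$. A quadratic factor of $x'^5-x^5$ defines a Fourier--Mukai kernel, through which $E$ acts on the whole Mukai lattice. Such factorizations are the permutation defects studied by Brunner and Roggenkamp \cite{BR}, and related Fibonacci defects occur in the physics of K3 surfaces \cite{AGHV}. We transport the kernel to Hilbert schemes, which have more deformations than the surface, and prove that it is semiregular there. The use of Hochschild cohomology to check semiregularity follows Markman \cite{M3}. The semiregularity theorem, in the form given by Perry \cite{P}, then yields cycles on an open set of periods. A theorem of O'Grady \cite{OG} on Hodge isometries carries them to $X$.

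\vspace{2ex}
The kernel is constructed in Section \ref{kernel} and deformed in Section \ref{deform}. In Section \ref{forms} we determine the Mukai lattice as a quadratic space over $E$ and prove both theorems.

\section{A Fourier--Mukai kernel with real multiplication}\label{kernel}

\subsection{The surface}\label{surface}
Give $x,y,z,w$ the degrees $2,2,1,5$ and put
\[
W=x^5+y^5+z^{10}+w^2 .
\]
The hypersurface $W=0$ in the weighted projective stack is smooth and has trivial canonical bundle. Its only points with non-trivial stabilizer are the five points with $z=w=0$, which are nodes of the coarse space. The minimal resolution $S$ is a K3 surface. By Orlov's theorem \cite{Or} and the McKay correspondence \cite{BKR}, $\Db(S)$ is equivalent to the category of graded matrix factorizations of $W$.

Let $\Lambda=H^*(S,\ZZ)$ with its Mukai form, again denoted by $q$, and let $\sigma_S$ span $H^{2,0}(S)$. The Fermat surface of degree ten dominates $S$, and $\sigma_S$ pulls back to an eigenvector of $\mu_{10}^4$. The eigenspaces of this group in the primitive cohomology are lines, and each has at most four Galois conjugates. Hence
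\begin{equation}\label{rankT}
\dim_\QQ T(S)\le4 .
\end{equation}

\subsection{The kernel}
Let $W'$ be a copy of $W$ in variables $x',y',z',w'$, and put
\[
\Gamma=\{(\lambda,\lambda')\in\Gm^2\mid \lambda^{10}=\lambda'^{10}\}\simeq\Gm\times\mu_{10}.
\]
The dg endofunctors of the category of graded matrix factorizations are described by $\Gamma$-equivariant factorizations of $W'-W$, see \cite[Section 5]{BFK}. By \cite{T} they are also described by kernels on $S\times S$, and the two descriptions have the same Ext groups.

A finitely generated graded module $M$ over
\[
A=\CC[x,y,z,w,x',y',z',w']/(W'-W)
\]
determines a graded matrix factorization. Inducing from the diagonal $\Gm$ to $\Gamma$, we get a kernel $[M]$ on $S\times S$. Exact sequences give triangles, and modules of finite projective dimension give zero. The graph of a diagonal symmetry of $W$, with a shift of the grading, gives the corresponding autoequivalence. By adjunction,
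\begin{equation}\label{sectors}
\Ext^i([M],[M])=\bigoplus_{\lambda\in\mu_{10}}\Ext^i(M,\lambda^*M).
\end{equation}
Here $\lambda$ acts on the primed variables, and the right hand side is computed in graded matrix factorizations.

Let $\zeta=e^{2\pi i/5}$. For $I\subset\ZZ/5$ put $p_I=\prod_{j\in I}(x'-\zeta^jx)$ and
\[
M_I=A/(p_I,\;y'-y,\;z'-z,\;w'-w).
\]
The kernel $U=[M_{\{1\}}(-2)]$ is an autoequivalence with powers $U^j=[M_{\{j\}}(-2j)]$. We define
\[
\tau=U^2\circ[M_{\{0,1\}}].
\]

\begin{Lemma}\label{action}
The kernel $\tau$ lies in $\Db(S\times S)$. Its action $t$ on $\Lambda$ is self-adjoint and satisfies $t^2+t=1$.
\end{Lemma}

\begin{proof}
The module $M_{\{0,\dots,l\}}$ has a filtration with quotients $M_{\{j\}}(-2j)$ for $0\le j\le l$. So $\tau$ is an extension of $U^2$ by $U^3$, and $t=u^2+u^3$, where $u$ is the isometry of $\Lambda$ induced by $U$. The module $M_{\ZZ/5}$ is the quotient of $A$ by the regular sequence $y'-y,\ z'-z,\ w'-w$, so $[M_{\ZZ/5}]=0$. This gives $1+u+u^2+u^3+u^4=0$. Thus $t=u^2+u^{-2}$, and both assertions on $t$ follow.
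\end{proof}

From now on we identify $E$ with $\QQ(t)$. Then $\Lambda$ is a module of rank $12$ over the ring of integers $\OO_E=\ZZ[t]$. Let $c=(-1\pm\sqrt5)/2$ be the number with $t\sigma_S=c\sigma_S$. The eigenvalues of $t$ are $c$ and $-1/c$, each with multiplicity $12$.

\subsection{Self-extensions}

\begin{Prop}\label{ext}
We have $\Ext^{<0}(\tau,\tau)=0$, $\Hom(\tau,\tau)=\CC$ and $\dim\Ext^2(\tau,\tau)=34$.
\end{Prop}

\begin{proof}
We evaluate (\ref{sectors}) for $M=M_{\{0,1\}}$. Grade the $\ZZ/2$-graded morphism complexes so that the variables have their given degrees and the differential has degree $5$. Then $\Ext^i$ is the part of the cohomology of degree $5i$ and parity $i$.

The factorization attached to $M$ is the tensor product of four factorizations of rank one, one for each variable. By the K\"unneth formula we may treat the variables separately. Let $s$ be a variable of degree $e$ and exponent $d=10/e$. For $I\subset\ZZ/d$ define $p_I\in\CC[s,s']$ as above, using $d$-th roots of unity. For $|I|=|J|$, the morphisms between the factorizations $(p_I,p_{I^c})$ and $(p_J,p_{J^c})$ of $s'^d-s^d$ have cohomology
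\begin{align*}
\text{even:}&\quad \CC[s,s']/(p_{I\cap J},\,p_{I^c\cap J^c}), &&\text{generated in degree } e\,|I\setminus J|,\\
\text{odd:}&\quad \CC[s,s']/(p_{I\setminus J},\,p_{J\setminus I}), &&\text{generated in degree } 5-e\,|I\setminus J|.
\end{align*}
Indeed, the closed even morphisms are the pairs $(g\,p_{J\setminus I},\,g\,p_{I\setminus J})$, and such a pair is null-homotopic exactly when $g$ lies in the first ideal. The odd case follows on replacing $J$ by $J^c$.

For $y,z,w$ we have $|I|=1$. If $\lambda$ fixes the variable, we get its Jacobian ring, in even parity. Otherwise we get one odd class, of degree $3$, $4$, $0$ respectively. For $x$, write $\lambda=e^{2\pi il/10}$. Then $J$ is the translate of $I=\{0,1\}$ by $\pm l$, and a basis of the cohomology has the following degrees:
\[
\begin{array}{c|c|c}
l \bmod 5&\text{even}&\text{odd}\\ \hline
0&0,2,2,4,4,6&\\
\pm1&2,4&3\\
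\pm2&&1,3,3,5
\end{array}
\]
All degrees are non-negative, and the identity spans the part of total degree $0$. It remains to count the even classes of degree $10$.

Let $l=0$. The Jacobian rings of $y$, $z$ and $w$ have bases in degrees $\{0,2,4,6\}$, $\{0,\dots,8\}$ and $\{0\}$. So we count the pairs of basis elements for $x$ and $y$ whose total degree lies between $2$ and $10$. This is the case for $22$ of the $24$ pairs.

Let $l=5$. Then $z$ and $w$ together give an even class of degree $4$. There are $6$ pairs for $x$ and $y$ of total degree $6$.

For the remaining $l$, the variables $y,z,w$ together give one class of degree $7$ and parity $l$. The class for $x$ must have degree $3$, so it is odd and $l$ must be odd. We get one class for each of $l=1,9$ and two for each of $l=3,7$.

The total is $22+6+2+4=34$.
\end{proof}

\noindent\emph{Remark.} The same count gives $\Ext^1=\Ext^3=0$ and $\Ext^4=\CC$. This agrees with the Riemann--Roch formula $\chi(\tau,\tau)=\tr(t^2)=36$.

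\section{Deformations of Hilbert schemes}\label{deform}

\subsection{Semiregularity}
A complex $K$ on a smooth projective variety $Z$ is \emph{semiregular} if the Buchweitz--Flenner map $\Ext^2(K,K)\to\HH_{-2}(Z)$ is injective. The following theorem builds on \cite{BF} and \cite{Pr}.

\begin{Thm}[Perry {\cite[Thm.~1.1]{P}}]\label{perry}
Let $\mathcal Z\to B$ be a smooth proper family over an irreducible complex variety. Let $K$ be a semiregular perfect complex on a fibre $Z_0$ with $\Ext^{<0}(K,K)=0$, and let $b\in H^2(Z_0,\QQ)$ be an algebraic class. If $e^{b}\operatorname{ch}(K)$ extends to a flat family of Hodge classes over $B$, then these classes are algebraic on every fibre.
\end{Thm}

Let $X$ be projective of $K3^{[n]}$ type with $n\ge2$. We use the Hochschild--Kostant--Rosenberg isomorphisms, twisted by the square root of the Todd class:
\[
\HH_i(X)\simeq\bigoplus_{j}H^{j+i,j}(X),\qquad
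\HH^2(X)\simeq H^2(\OO_X)\oplus H^1(\mathcal T_X)\oplus H^0(\textstyle\bigwedge^2\mathcal T_X).
\]
Thus $\dim\HH^2(X)=23$. Under these isomorphisms Hochschild cohomology acts on Hochschild homology by contraction \cite{CRV}. We equip $H^*(X,\CC)$ with the Mukai pairing, which is the Poincar\'e pairing multiplied by $(-1)^j$ on $H^{2j}\times H^{4n-2j}$.

\begin{Lemma}\label{contraction}
\emph{(i)} The elements of $\HH^2(X)$ are skew-adjoint for the Mukai pairing.

\emph{(ii)} If $\omega\in\HH_2(X)$ has a non-zero component in $H^{2,0}(X)$, then the map $\xi\mapsto\xi\omega$ is injective on $\HH^2(X)$.
\end{Lemma}

\begin{proof}
(i) The first and third summands of $\HH^2(X)$ are self-adjoint for the Poincar\'e pairing and change the cohomological degree by $\pm2$. The second summand acts by derivations and preserves the degree.

(ii) Let $\sigma$ be the $(2,0)$-component of $\omega$, and suppose that $\xi=(a,\mu,\pi)$ kills $\omega$. The components of $\xi\omega$ of types $(0,0)$, $(1,1)$ and $(2,2)$ show in turn that $\pi\lrcorner\,\sigma$, $\mu\lrcorner\,\sigma$ and $a\wedge\sigma$ vanish. At each step the corresponding component of $\xi$ is zero, because $\sigma$ is symplectic.
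\end{proof}

For $K\in\Db(X\times X)$, acting on cohomology by $k$, put
\[
\mathfrak a(K)=\{(\xi,\xi')\in\HH^2(X)^{\oplus2}\mid \xi'k=k\xi\}.
\]

\begin{Lemma}\label{criterion}
If $\dim\Ext^2(K,K)+\dim\mathfrak a(K)\le46$, then $K$ is semiregular.
\end{Lemma}

\begin{proof}
The semiregularity map is part of a map $\Ext^*(K,K)\to\HH_{-*}(X\times X)$ which is linear over $\HH^*(X\times X)$ and sends the identity to the Mukai vector of $K$. So the composition
\[
\HH^2(X)^{\oplus2}=\HH^2(X\times X)\longrightarrow\Ext^2(K,K)\longrightarrow\HH_{-2}(X\times X)
\]
is contraction with this vector. Contraction on the second factor composes $k$ with an element of $\HH^2(X)$ on the left. Contraction on the first factor composes $k$ on the right with a Poincar\'e transpose, and transposition is an automorphism of the space $\HH^2(X)$ by the previous proof. The kernel of the composition is therefore isomorphic to $\mathfrak a(K)$. Its rank is then at least $\dim\Ext^2(K,K)$, which forces the second arrow to be injective.
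\end{proof}

\subsection{The kernel on a Hilbert scheme}\label{hilbert}
Call $v\in\Lambda$ a \emph{Hilbert vector} if some autoequivalence $G$ of $\Db(S)$ sends $v$ to $(1,0,1-n)$ with $n\ge2$. Fix such $v$ and $G$, and put $X_0=S^{[n]}$. Let
\[
F:\Db(S)\to\Db(X_0)
\]
be $G$ followed by the transform whose kernel is the universal ideal sheaf, and let $R$ be its right adjoint. Addington \cite{A} proved that there is an isomorphism of kernels
\begin{equation}\label{monad}
R\circ F\simeq\OO_\Delta\oplus\OO_\Delta[-2]\oplus\dots\oplus\OO_\Delta[2-2n].
\end{equation}
Let $f$ and $r$ be the induced maps on cohomology. They are adjoint for the Mukai pairings, and $rf=n$ by (\ref{monad}). For $x\in v^\perp$ the class $f(x)$ has rank zero, and its component in degree two defines Mukai's Hodge isometry
\[
\theta:v^\perp\xrightarrow{\ \sim\ }H^2(X_0,\ZZ).
\]

\begin{Prop}\label{semiregular}
The kernel $K=F\circ\tau\circ R$ on $X_0\times X_0$ is semiregular and has no negative self-extensions.
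\end{Prop}

\begin{proof}
By adjunction and (\ref{monad}),
\[
\Ext^i(K,K)=\Ext^i(\tau,\,RF\circ\tau\circ RF)=\bigoplus_{0\le j,j'<n}\Ext^{i-2j-2j'}(\tau,\tau).
\]
By Proposition \ref{ext}, this vanishes for $i<0$ and has dimension $36$ for $i=2$. In view of Lemma \ref{criterion}, it suffices to show that $\dim\mathfrak a(K)\le10$.

The map $k=ftr$ is self-adjoint. If $\xi'k=k\xi$, then taking adjoints gives $\xi k=k\xi'$, by Lemma \ref{contraction}(i). The class $\omega=f(\sigma_S)$ satisfies $k\omega=nc\,\omega$. Hence
\begin{equation}\label{eigen}
k(\xi\omega)=nc\,\xi'\omega,\qquad k(\xi'\omega)=nc\,\xi\omega .
\end{equation}
So $\xi\omega=f(x)$ for some $x\in\HH_0(S)$. Since $kf=nft$ and $f$ is injective, (\ref{eigen}) gives $t^2x=c^2x$, that is, $tx=cx$. The $c$-eigenspace of $t$ has dimension $12$ and contains $\sigma_S$ and $\overline{\sigma}_S$. Its intersection with $\HH_0(S)$ therefore has dimension $10$.

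Finally, $\omega$ has $(2,0)$-component $\theta(\sigma_S)\ne0$. By (\ref{eigen}) and Lemma \ref{contraction}(ii), the class $x$ determines both $\xi$ and $\xi'$.
\end{proof}

\subsection{Deforming the kernel}\label{deforming}
We identify the cohomology of a small deformation $X'$ of $X_0$ with that of $X_0$ by parallel transport. Then $X'$ defines a Hodge structure on $\Lambda_\QQ$, for which $v$ is a Hodge class and $\theta$ is a Hodge isometry. We regard $\Lambda_\QQ$ and $H^*(X',\QQ)$ as Hodge structures of weight zero by the usual Tate twists. The following is the Hodge-theoretic form of the monodromy invariance of the normalized universal class.

\begin{Thm}[Markman \cite{M1}, see also \cite{CM}]\label{markman}
There is a class $\eta\in\NS(X_0)_\QQ$ such that $\tilde f=e^\eta f:\Lambda_\QQ\to H^*(X',\QQ)$ is a morphism of Hodge structures for every small deformation $X'$ of $X_0$.
\end{Thm}

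The degree two component of $\tilde f$ is $\theta$ on $v^\perp$. It vanishes on $v$, because a very general $X'$ has no non-zero Hodge class of degree two. Let $\tilde r=re^{-\eta}$ be the adjoint of $\tilde f$.

Write $N_S=T(S)^\perp\subset\Lambda_\QQ$. Let $N\subset N_S$ be a non-degenerate $E$-subspace such that
\begin{equation}\label{ample}
v\in N\quad\text{and}\quad\theta(N\cap v^\perp)\text{ contains an ample class }h.
\end{equation}
Put $T=N^\perp$ and
\[
D=\{[\sigma]\in\mathbb P(T_\CC)\mid t\sigma=c\sigma,\ q(\sigma,\sigma)=0,\ q(\sigma,\overline\sigma)>0\}.
\]
This is a complex manifold containing $[\sigma_S]$. For $[\sigma]\in D$ near $[\sigma_S]$, let $X_\sigma$ be the deformation of $X_0$ with period $\theta(\sigma)$. It is polarized by $h$, and $T(X_\sigma)\subset\theta(T)$.

\begin{Prop}\label{local}
For all $[\sigma]\in D$ near $[\sigma_S]$, the endomorphism $\theta t\theta^{-1}$ of $\theta(T)$ is induced by an algebraic cycle on $X_\sigma\times X_\sigma$.
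\end{Prop}

\begin{proof}
Since $t$ is self-adjoint and $\sigma$ is an eigenvector, $t$ preserves the Hodge structure which $X_\sigma$ defines on $\Lambda_\QQ$. By Theorem \ref{markman}, $\tilde ft\tilde r$ is a Hodge endomorphism of $H^*(X_\sigma,\QQ)$. It is induced by $\kappa\sqrt{\operatorname{td}}$, where
\[
\kappa=\exp(p_2^*\eta-p_1^*\eta)\operatorname{ch}(K).
\]
Hence $\kappa$ is a Hodge class on $X_\sigma\times X_\sigma$.

Choose an algebraic family of polarized varieties which is locally universal at $(X_0,h)$. By \cite{CDK}, the connected component through $\kappa$ of the locus of Hodge classes on the squares of the fibres is an algebraic variety. It contains the germ of $D$ at $[\sigma_S]$. Let $B$ be an irreducible component containing this germ. By Proposition \ref{semiregular}, Theorem \ref{perry} applies over $B$. So $\tilde ft\tilde r$ is algebraic on $X_\sigma$.

Let $x\in T$. As $q(\theta x,h)=0$, the Fujiki relation gives
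\[
\int y\cdot\theta(x)\cdot h^{2n-2}=C\,q(y,\theta x)\qquad\text{for all }y\in H^2(X_\sigma,\QQ),
\]
with a constant $C\ne0$. By the description of $\tilde f$ in degree two, this means that $\tilde r(\theta(x)h^{2n-2})=-Cx$. The degree two component of $\tilde ft\tilde r(\theta(x)h^{2n-2})$ is therefore $-C\,\theta(tx)$. Thus the codimension two part of $\kappa\sqrt{\operatorname{td}}$, multiplied by $-C^{-1}p_1^*h^{2n-2}$, is the required cycle.
\end{proof}

\section{Fourfolds with real multiplication by $\QQ(\sqrt5)$}\label{forms}

We use Witt's theorems, the Hasse principle for representations of quadratic forms and weak approximation on quadrics without further comment; see \cite{OM}. We write $Q(x)$ for $Q(x,x)$.

\subsection{The Mukai lattice over $E$}\label{mukai}
As $t$ is self-adjoint, the Mukai form is the trace of a symmetric $E$-bilinear form $Q$ on $\Lambda_\QQ$.

\begin{Lemma}\label{hyperbolic}
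The $\OO_E$-lattice $(\Lambda,\sqrt5\,Q)$ is a sum of six hyperbolic planes at every finite place. At both real places the positive index of $Q$ is even.
\end{Lemma}

\begin{proof}
The different of $E$ is $(\sqrt5)$ and $q$ is unimodular. So $\sqrt5\,Q$ is a perfect pairing with values in $\OO_E$. For $x\in\Lambda$ and $a\in\OO_E$, the integer $\tr(a^2Q(x))=q(ax,ax)$ is even. Every element of $\OO_E/2=\mathbb F_4$ is a square, so $\sqrt5\,Q(x)\in2\OO_E$.

The lattice is therefore even and unimodular, and its discriminant algebra is unramified at all finite places. The narrow class number of $E$ is one, so the discriminant is trivial. This gives the assertion at the real places. At a finite place, the reduction of the quadratic form $\frac12\sqrt5\,Q(x)$ is non-degenerate with trivial discriminant. It is thus hyperbolic, and we conclude by Hensel's lemma.
\end{proof}

Let $\epsilon$ be the real place of $E$ with $\epsilon(t)=c$. The space $T(S)$ has positive index two at $\epsilon$ and is negative definite at the other real place. By (\ref{rankT}), $\dim_ET(S)=2$ and $\dim_EN_S=10$. The form $q$ has positive index two on $N_S$. By the lemma, $N_S$ has positive index two at one real place $\epsilon'$, which may or may not be $\epsilon$, and is negative definite at the other. We call an element of $E$ \emph{admissible} if it is positive at $\epsilon'$ and negative at the other real place.

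\subsection{Choice of a Hilbert scheme}

\begin{Lemma}\label{choice}
Let $\beta,\gamma\in E$ be admissible. There are a Hilbert vector $v$ with $Q(v)\in\beta\,\QQ^{*2}$ and an $E$-subspace $N\subset N_S$, isometric to $\langle\beta,\gamma\rangle$, which satisfy (\ref{ample}).
\end{Lemma}

\begin{proof}
Put $L=N_S\cap\Lambda$. Fix a finite place of $E$, and write the completion of $\Lambda$ as a sum $I\oplus I'$ of dual isotropic submodules of rank six. As $\dim_ET(S)=2$, the completion of $L$ contains direct summands of rank four of $I$ and of $I'$. The pairing between these is non-zero modulo the maximal ideal. So the completion of $L$ contains a hyperbolic plane for $\sqrt5\,Q$.

For each prime $p$ we thus find a hyperbolic pair $e,e'$ in the $\OO_E\otimes\ZZ_p$-module $L\otimes\ZZ_p$. For large $j$, the vector
\[
v_p=e+\tfrac12\sqrt5\,p^{2j}\beta\,e'
\]
is integral and satisfies $Q(v_p)=p^{2j}\beta$ and $q(v_p,L\otimes\ZZ_p)=\ZZ_p$. The quadric $Q=\beta$ in $N_S$ has a rational point because $\beta$ is admissible. Choose one which is close to $p^{-j}v_p$ for all $p$ dividing the discriminant of $L$, and let $v$ be a rational multiple of it which is primitive in $L$. Then $q(v,L)=\ZZ$.

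We may assume that $\tr\beta>0$; this is the only case we use, and it is implicit in the definition of a Hilbert vector. Write $q(v,v)=2n-2$. Since $S$ has Picard number $18$, the lattice $\NS(S)$ contains a hyperbolic plane \cite[Ch.~14]{H2}, and so $L$ contains two orthogonal ones. By Eichler's criterion \cite[Prop.~3.3]{GHS}, some isometry of $L$ which is trivial on the discriminant group sends $v$ to $(1,0,1-n)$. It extends to a Hodge isometry of $\Lambda$. After composing if necessary with $-1$ on $H^2(S,\ZZ)$, which fixes $(1,0,1-n)$, this isometry is induced by an autoequivalence \cite[Ch.~10]{H1}. So $v$ is a Hilbert vector.

Let $\theta(x)$ be an ample class on $X_0$, and write $x=av+x_0$ with $a\in E$ and $Q(v,x_0)=0$. The plane spanned by $v$ and $x$ is positive definite for $q$. So is its projection to the summand of $N_S\otimes\RR$ belonging to $\epsilon'$, because the other summand is negative definite. Hence $Q(x_0)$ is admissible.

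The orthogonal complement of $Ev$ in $N_S$ has dimension nine and represents $\gamma$. By real approximation it contains vectors $x_1$, arbitrarily close to $x_0$, with $Q(x_1)\in\gamma E^{*2}$. Then $av+x_1\in v^\perp$, and $\theta(av+x_1)$ is still ample. Take $N=Ev\oplus Ex_1$.
\end{proof}

\noindent\emph{Convention.} Lemma \ref{choice} is to be read with the hypothesis $\tr\beta>0$, as in its proof. Below we apply it with $\tr\beta=2$.

\subsection{Proof of Theorem \ref{main}}
We need the following extension of the main theorem of \cite{M2}.

\begin{Thm}[O'Grady \cite{OG}]\label{ogrady}
Let $X_1$ and $X_2$ be projective hyperk\"ahler manifolds of types $K3^{[a_1^2+1]}$ and $K3^{[a_2^2+1]}$, where $a_1,a_2\ge1$. Every Hodge isometry $H^2(X_1,\QQ)\to H^2(X_2,\QQ)$ is induced by an algebraic cycle.
\end{Thm}

Let $X$ be as in Theorem \ref{main}, so that $m=\dim_ET(X)\le10$. Embed $E=\QQ(t)$ in $E_X$ in such a way that $t$ acts on $H^{2,0}(X)$ by $c$.

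We first embed $(T(X),Q)$ isometrically in $(\Lambda_\QQ,Q)$. It suffices to do so at every place. At $\epsilon$ and at the other real place, $T(X)$ has signatures $(2,m-2)$ and $(0,m)$. By Section \ref{mukai}, the signatures of $\Lambda_\QQ$ are either $(4,8)$ and $(0,12)$, or both $(2,10)$. So there is no obstruction at infinity.

At a finite place $\Lambda_\QQ$ is hyperbolic by Lemma \ref{hyperbolic}. An embedding therefore exists as soon as $m+m_0\le12$, where $m_0$ is the dimension of the anisotropic part of $T(X)$ at that place. We have $m_0\le4$ and $m_0\equiv m$ modulo $2$, so the only problem is $m=10$, $m_0=4$. In that case the completion of $C^0(Q)$ is a product of two matrix algebras over the quaternion division algebra. This is excluded by assumption.

Let $N'$ be the orthogonal complement of $T(X)$ in $\Lambda_\QQ$. Its positive indices are those of $N_S$. Since $H^2(X,\QQ)\oplus\langle2\rangle$ is isometric to $\Lambda_\QQ$, we have $(N',q)\simeq\NS(X)_\QQ\oplus\langle2\rangle$. So $N'$ contains a vector $y$ with $q(y,y)=2$. The element $\beta=Q(y)$ is admissible and has trace $2$. Choose $y'\in N'$ with $Q(y,y')=0$ such that $\gamma=Q(y')$ is admissible.

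Let $v$ and $N$ be given by Lemma \ref{choice}. Then $2n-2=q(v,v)=2a^2$ for a positive rational number $a$. It is necessarily an integer, and $n=a^2+1$. An $E$-linear isometry of $\Lambda_\QQ$ carries $Ey\oplus Ey'$ to $N$. So we may assume that $T(X)\subset T=N^\perp$, and then the period $[\sigma]$ of $X$ lies in the domain $D$ of Section \ref{deforming}.

At the place $\epsilon$ the space $T$ has signature $(2,8)$. The group $\SO(2,8)$ acts transitively on $D$, and $\SO(T,Q)(E)$ is dense in it. After changing the embedding once more, we may assume that $[\sigma]$ is close enough to $[\sigma_S]$ for Proposition \ref{local} to apply.

Now $\theta$ restricts to a Hodge isometry $T(X)\to T(X_\sigma)$. Since $n-1$ is a square, the quadratic spaces $H^2(X,\QQ)$ and $H^2(X_\sigma,\QQ)$ are isometric. So this restriction extends to a Hodge isometry between them. By Theorem \ref{ogrady}, it is algebraic, and so is its inverse. By Proposition \ref{local}, $\theta t\theta^{-1}$ is algebraic on $T(X_\sigma)$. Hence $t$ is algebraic on $T(X)$. As $E=\QQ\oplus\QQ t$, the theorem follows. \hfill$\Box$

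\subsection{Proof of Theorem \ref{second}}
(i) Suppose first that $Y$ is of $K3^{[2]}$ type, and write $T=T(Y)$. The Lefschetz standard conjecture holds for $Y$ by \cite{CM}, so the class in $T\otimes T$ dual to $q$ is algebraic. The Hodge classes in $T\otimes T$ are its images under $E$ acting on one factor. They are algebraic by Theorem \ref{main}.

The special Mumford--Tate group of $T$ is $\operatorname{Res}_{E/\QQ}\SO(Q)$ by \cite{Z}. Over $\CC$ it is a product of two copies of $\SO_{10}$. By classical invariant theory, the Hodge classes in $T^{\otimes j}$ for $j<10$ are linear combinations of products of Hodge classes in $T\otimes T$. Hence all Hodge classes in $H^2(Y,\QQ)^{\otimes j}$ are algebraic for $j<10$. The ring $H^*(Y,\QQ)$ is generated in degree two. By semisimplicity, every Hodge class on $Y\times Y$ is a sum of images of such classes, with $j\le8$, under cup product. It is therefore algebraic.

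If $Y$ is a K3 surface, put $X=Y^{[2]}$. If $Y$ is a cubic fourfold, let $X$ be its variety of lines. In both cases the universal family induces a Hodge isomorphism $\alpha:T(Y)\to T(X)$ which is an isometry up to sign; for cubics see \cite{BD}. If $h$ is ample on $X$, then ${}^t\alpha\circ h^2\circ\alpha$ is a non-zero scalar on $T(Y)$. So $\alpha^{-1}$ is algebraic, and Theorem \ref{main} shows that $E$ acts algebraically on $T(Y)$. The complement of $T(Y)$ in $H^*(Y,\QQ)$ consists of algebraic classes, by the Lefschetz theorem on $(1,1)$-classes and by \cite{Zu}. Thus the projector onto $T(Y)$ is algebraic, and the Hodge conjecture for $Y\times Y$ follows.

\vspace{1ex}
(ii) Let $p\equiv11$ modulo $15$ be a prime. It splits in $E$, which has class number one and a unit of norm $-1$. So there is an admissible $\beta\in E$ of norm $-p$. Embed $N=\langle\beta,3\beta\rangle$ in $N_S$ and put $T=N^\perp\subset\Lambda_\QQ$. This space has signatures $(2,8)$ and $(0,10)$. At every finite place it is Witt equivalent to a binary form, so its even Clifford algebra splits there. Its period domain $D$ has dimension eight. A very general point of $D$ makes $T$ an irreducible Hodge structure with endomorphism field $E$, by \cite[Lemma 3.2]{vG}.

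The trace form of $\langle\beta\rangle$ has determinant $-5p$. So $(N,q)$ is a multiple of $\langle1,3\rangle\otimes\langle1,-5p\rangle$. This is the norm form of an indefinite quaternion algebra, and it is isometric to all its non-zero rational multiples. With $A_2=\langle2,6\rangle$ we get
\[
(N,q)\simeq A_2\oplus A_2(-5p).
\]
This form is anisotropic over $\QQ_p$, because $-3$ is not a square modulo $p$.

It follows that $T\oplus A_2(-5p)$ is the orthogonal complement of $A_2$ in $\Lambda_\QQ$. Up to sign, this is the rational primitive cohomology of a cubic fourfold. For a very general point of $D$ its Hodge classes form the summand $A_2(-5p)$. They include no vector of square $-2$ or $-6$, since $N$ is anisotropic. By the description of the image of the period map due to Laza \cite{La} and Looijenga \cite{Lo}, such a point is the period of a smooth cubic fourfold $Y$. We obtain an eight-dimensional family whose very general member satisfies the assumptions of (i).

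The Mukai lattice and the K3 lattice are hyperbolic over every $\QQ_\ell$. Hence the anisotropic part of $T$ over $\QQ_p$ has dimension four. For a K3 surface of Picard number two, the anisotropic part of the transcendental lattice has dimension at most two, and this remains true after scaling. This proves the assertion on $T(Y)$.

Finally, $p$ is the only prime greater than $5$ at which $(N,q)$ is anisotropic. So different primes $p$ give different families. \hfill$\Box$

\end{document}
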